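\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Reduce}{\textup{\texttt{Reduce}}}
\newcommand{\Search}{\textup{\texttt{Search}}}

\title{Finding any order pattern with nearly $1/\eps$ queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the number of queries needed to locate a fixed order pattern $\pi$ in a sequence $f\colon[n]\to\R$ that is $\eps$-far from $\pi$-free. For every $\pi$ and every $\delta\in(0,1]$, we give an adaptive algorithm making $\eps^{-1-\delta}(\log n)^{O(1/\delta)}$ queries. Since $\Omega(1/\eps)$ queries are necessary, the optimal exponent of $1/\eps$ is $1$, whatever the pattern. In particular, if $f$ contains $m$ disjoint copies of $\pi$, then a copy can be found with $n^{1+o(1)}/m$ queries. The adaptive algorithm of Newman and Varma (2024) for general patterns makes $\eps^{-\Theta(\log\log n)}n^{o(1)}$ queries, which gives no saving when $\eps$ is polynomially small.
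\end{abstract}

\section{Introduction}

Let $\pi$ be a permutation of $[k]$. A \emph{$\pi$-copy} in a sequence $f\colon[n]\to\R$ is a tuple of indices $i_1<\dots<i_k$ with $f(i_a)<f(i_b)$ whenever $\pi(a)<\pi(b)$. The sequence is \emph{$\pi$-free} if it has no $\pi$-copy, and \emph{$\eps$-far} from $\pi$-free if at least $\eps n$ entries must be changed to make it so. The following problem, which goes back to Newman, Rabinovich, Rajendraprasad and Sohler~\cite{NRRS19}, is the search form of testing $\pi$-freeness with one-sided error.
\begin{quote}\itshape
How many entries of a sequence that is $\eps$-far from $\pi$-free must be read in order to find a $\pi$-copy with probability at least $9/10$?
\end{quote}

For $k=2$ this is monotonicity testing, and the answer is $\Theta(\eps^{-1}\log(\eps n))$~\cite{EKKRV00,F04,Bel18}. About $1/\eps$ queries may be needed just to meet an entry that belongs to a copy, and finding a whole copy costs only a logarithmic factor more.

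For longer patterns, attention has centered on constant $\eps$, and the bounds deteriorate quickly as $\eps$ decreases. For monotone $\pi$, Ben-Eliezer, Canonne, Letzter and Waingarten~\cite{BCLW19} determined the optimal non-adaptive dependence on $n$ to be $(\log n)^{\lfloor\log_2k\rfloor}$, using an algorithm whose cost grows roughly as $\eps^{-1-\lfloor\log_2k\rfloor}$. For arbitrary $\pi$, Newman and Varma~\cite{NV24} gave an adaptive algorithm making $\tilde O\big((k/\eps)^{\Theta(\log\log n)}n^{k/\log\log\log n}\big)$ queries.

We show that the picture for $k=2$ holds for all patterns and all distances: up to lower-order factors, finding a whole copy is no harder than meeting one of its entries.

\begin{theorem}\label{thm:intro-ub}
Fix $k\ge2$ and a permutation $\pi$ of $[k]$. For every $\eps\in(0,1)$ there is an adaptive algorithm that, given query access to $f\colon[n]\to\R$ which is $\eps$-far from $\pi$-free, outputs a $\pi$-copy with probability at least $9/10$, and makes at most
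\[
\frac1\eps\cdot 2^{O\left(\sqrt{\log(1/\eps)\,\log\log n}\right)}\cdot(\log n)^{O(1)}
\]
queries. The implied constants depend only on $k$.
\end{theorem}

By the AM--GM inequality, the bound is at most $\eps^{-1-\delta}(\log n)^{O(1/\delta)}$ for every $\delta\in(0,1]$. A standard argument shows that the exponent $1$ cannot be lowered for any pattern.

\begin{proposition}\label{prop:intro-lb}
Let $\pi$ have length $k\ge2$ and let $1/n\le\eps\le1/(2k)$. Distinguishing $\pi$-free sequences from $\eps$-far ones requires $\Omega(1/(k\eps))$ queries, even adaptively and with two-sided error.
\end{proposition}

\begin{corollary}\label{cor:exponent}
For every fixed $\pi$ of length at least $2$ and every fixed $\gamma\in(0,1]$, the query complexity of testing $\pi$-freeness at distance $\eps=n^{-\gamma}$ is $n^{\gamma+o(1)}$.
\end{corollary}

For constant $\eps$, Theorem~\ref{thm:intro-ub} gives the polylogarithmic bound asked for in~\cite{NRRS19} and conjectured in~\cite{NV24}. We count only queries, and we have not optimized the power of $\log n$, which grows with $k$ in our proof. We do not know whether the middle factor in Theorem~\ref{thm:intro-ub} can be removed.

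\subsection{Related work}

For monotone patterns, Ben-Eliezer, Letzter and Waingarten~\cite{BLW22} gave an adaptive algorithm making $\eps^{-O(k)}\log n$ queries for fixed $k$. For the pattern $(1,3,2)$, a polylogarithmic adaptive algorithm appears in~\cite{NRRS19}, and Zhang~\cite{Z20} improved it to $O(\eps^{-2}\log^4n)$ queries.

Adaptivity is necessary in Theorem~\ref{thm:intro-ub}: for every non-monotone pattern, non-adaptive algorithms need $\Omega(\sqrt n)$ queries~\cite{NRRS19}. Ben-Eliezer and Canonne~\cite{BC18} showed that the hardest patterns of length $k\ge3$ have non-adaptive complexity $\Theta(\eps^{-1/(k-1)}n^{1-1/(k-1)})$. In the regime of Corollary~\ref{cor:exponent}, their bound $n^{1-(1-\gamma)/(k-1)}$ is the best published one we know of for general patterns, even with adaptivity.

Chandramouleeswaran, Mishra and Varma~\cite[Theorem~1.1]{CMV26} reduce $\eps$-testing of sequences with at most $r$ distinct values to $(\eps/2)$-testing of sequences of length $O(kr^{k-1}\eps^{-2}\log(2r/\eps))$, preserving one-sided error. With Theorem~\ref{thm:intro-ub}, this gives a tester making $\eps^{-1-\delta}(\log(2r/\eps))^{O(1/\delta)}$ queries for such sequences.

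At the extreme $\eps=1/n$ lies exact pattern matching, which Guillemot and Marx~\cite{GM14} solved in linear time for fixed $\pi$, using the theorem of Marcus and Tardos~\cite{MT04}.

Our proof owes most to~\cite{NV24} and~\cite{GM14}. From the former we take the plan of gridding the graph of $f$, using the Marcus--Tardos theorem to show that the gridding is sparse, and recursing on the connected pieces of a copy. From the latter we take decompositions of bounded width, in a parallel form similar to that of~\cite{BGKTW21}, and the enumeration of their connected sets. We also use sparse neighborhood covers in the spirit of~\cite{AP90}, and Levin's work investment strategy (see~\cite{G17}).

\subsection{Our techniques}

A recursive search that tries $1/\eps$ locations at each level pays a power of $1/\eps$ that grows with $k$. We avoid this by the following accounting. Suppose the current problem has density $1/X$, so that we hope to solve it with about $X$ queries. A subproblem that occupies a fraction $w$ of the domain and holds a fraction $\rho$ of the copies should cost about $Xw/\rho$. We guess $\rho$ and run each subproblem with probability $\rho$. This is likely to catch a useful one, and the expected cost is $X\sum w$. We therefore need a family of subproblems that has small total width, can be sampled cheaply, and makes progress.

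To build it, we cut the domain into a hierarchy of \emph{columns} and the range into a hierarchy of \emph{rows}. Queries do not let us look up the positions at which a given value occurs, so each row keeps a list of the columns in which it has been seen. Rows are cut so that these lists have constant length. A column may appear in many lists; if it appears in more than $B$, we call it a \emph{hub}. The Marcus--Tardos theorem implies that, outside the regions where the samples already contain $\pi$, hubs make up an $O(1/B)$ fraction of each level.

Follow a copy down the hierarchy for as long as its entries are linked by shared rows and columns. One of two things eventually happens. The copy may fall into two groups that share no row or column, and these can be searched for independently. Or one entry may land in a small part of the domain, such as the hubs. In that case we restrict this one entry to that part, and its density rises by a factor of nearly $B$. Each entry has its own domain and its own density, and the hierarchy is rebuilt after every step to reflect them.

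Listing all tuples of linked columns as subproblems would give total width $B^{\Theta(k)}$, which outweighs the gain of $B$. The main structural lemma avoids this loss. It pools the neighborhoods of all the columns below a common ancestor $k$ levels up, and shows that the resulting \emph{clusters} have constant total width. Thus each step loses only a polylogarithmic factor, and there are $O(1+\log_B(1/\eps))$ steps. Exploring a cluster costs $B^{O(1)}X$ queries, but this factor $B^{O(1)}$ does not compound over the recursion. Balancing the two losses gives Theorem~\ref{thm:intro-ub}.

\subsection{Organization}

Section~\ref{sec:structure} constructs the subproblems and proves the structural result, Theorem~\ref{thm:structure}. Section~\ref{sec:algorithm} derives the algorithm from it. Section~\ref{sec:lb} proves Proposition~\ref{prop:intro-lb}.

\subsection{Notation and Preliminaries}

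Throughout, $k\ge2$ and $\pi$ are fixed, implied constants depend only on $k$, and logarithms are in base $2$ unless indicated. We assume that $n$ is large in terms of $k$, since otherwise we can read all of $f$. We write $\#S$ for cardinality and $|E|$ for the Lebesgue measure of $E\subseteq[0,1)$.

\begin{fact}[see~\cite{NV24}]\label{fact:packing}
If $f$ is $\eps$-far from $\pi$-free, then it has at least $\eps n/k$ pairwise disjoint $\pi$-copies.
\end{fact}

Indeed, take a maximal disjoint family and overwrite each of its entries by the nearest entry outside the family (or by $0$ if there is none). The result is $\pi$-free, because a copy has distinct values.

We will work with an injective map $g$ from $[0,1)$ to a linearly ordered set $\Omega$, and picture $x$ as the point $(x,g(x))$. For intervals $J\subseteq[0,1)$ and $R\subseteq\Omega$, the \emph{box} $J\times R$ is the set $\{x\in J:g(x)\in R\}$. A finite set $P\subseteq[0,1)$ \emph{contains a grid} if there are $3k$ disjoint intervals of $[0,1)$ and $3k$ disjoint intervals of $\Omega$ such that all $9k^2$ boxes they form meet $P$. Otherwise $P$ is \emph{grid-free}.

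\begin{fact}[Marcus and Tardos~\cite{MT04}]\label{fact:MT}
There is an integer $c=c(k)\ge1$ such that, for any $m_1$ disjoint intervals of $[0,1)$ and any $m_2$ disjoint intervals of $\Omega$, a grid-free set meets at most $c(m_1+m_2)$ of the boxes they form.
\end{fact}

This is their linear bound on the number of ones in a $0$--$1$ matrix avoiding a fixed permutation matrix. We apply it to a permutation matrix of order $9k^2$ with a one in each block of its $3k\times3k$ subdivision.

Boxes have VC-dimension at most $4$, so the epsilon-net theorem applies to them.

\begin{fact}[\cite{HW87,BEHW89}]\label{fact:net}
For $\eta\in(0,1/2)$ there is $q(\eta)=O(\eta^{-1}\log(1/\eta))$ such that, with probability at least $1-\eta$, a sample of $q(\eta)$ independent points from a distribution on $[0,1)$ meets every box of probability at least $\eta$. In particular, the supremum of the probabilities of the boxes avoiding the sample has expectation at most $2\eta$.
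\end{fact}

\section{Structural Result}\label{sec:structure}

\subsection{Tasks}

The subproblems in our recursion have the following form.

\begin{definition}
A \emph{task} $\tau$ consists of a nonempty set $A\subseteq[k]$ and, for each $a\in A$, a distribution $\mu_a$ on $[n]$, an interval $Y_a\subseteq\R$, and a number $X_a\ge1$. Its \emph{size} is $X(\tau)=\max_aX_a$.

A \emph{solution} is a tuple $(i_a)_{a\in A}$ such that $\mu_a(i_a)>0$ and $f(i_a)\in Y_a$ for all $a$, with $i_a<i_b$ whenever $a<b$, and $f(i_a)<f(i_b)$ whenever $\pi(a)<\pi(b)$. The task is \emph{feasible} if some distribution on solutions satisfies $\Pr[i_a=i]\le X_a\mu_a(i)$ for all $a\in A$ and $i\in[n]$.
\end{definition}

\begin{definition}
A task is \emph{split} along a partition of $A$ into two nonempty parts if the following holds for all $a,b$ in different parts. If $a<b$, then $\max\operatorname{supp}\mu_a\le\min\operatorname{supp}\mu_b$. If $\pi(a)<\pi(b)$, then every element of $Y_a$ is smaller than every element of $Y_b$. The restrictions of the task to the two parts are its \emph{halves}.
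\end{definition}

The halves of a feasible split task are feasible. Any solutions of the two halves together form a solution of the whole: their values are in the required strict order, so their indices are distinct, and hence also in the required strict order.

For the rest of this section, fix a task $\tau$ with $\#A\ge2$ and size $X\le n^{2k}$, an element $a_0\in A$, and an integer $2\le B\le n$.

We stretch the domain so that all the $\mu_a$ receive equal weight. Let $\mu$ be their average. Cut $[0,1)$ into consecutive half-open segments of lengths $\mu(1),\dots,\mu(n)$, and let $\iota(x)$ be the index of the segment containing $x$. Let $\nu_a$ be the distribution on $[0,1)$ with density $\mu_a(\iota(x))/\mu(\iota(x))$, which is at most $k$. Order $\Omega=\R\times[0,1)$ lexicographically, and put
\[
g(x)=\big(f(\iota(x)),\,x\big).
\]
To \emph{query} $x$ means to query $f(\iota(x))$. The second coordinate of $g$ breaks ties, and the next lemma shows that a grid yields a genuine copy in spite of this.

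\begin{lemma}\label{lem:grid}
If $P$ contains a grid, then $\iota(P)$ contains a $\pi$-copy of $f$.
\end{lemma}

\begin{proof}
Number the intervals of the grid in increasing order in both directions. Choose $x_{a,r}\in P$ in the box formed by the $a$-th interval of $[0,1)$ and the $r$-th interval of $\Omega$. Suppose that $x_{a,r}$ and $x_{b,r'}$ have the same $f$-value, where $r'\ge r+3$. Then $x_{3k,r+1}$ and $x_{1,r+2}$ have this value too. Now $g(x_{3k,r+1})<g(x_{1,r+2})$ forces $x_{3k,r+1}<x_{1,r+2}$, which is false.

So the points $x_{a,3\pi(a)}$, for $a\in[k]$, have distinct $f$-values, ordered according to $\pi$. Their indices are therefore distinct, and they increase with $a$ because $\iota$ is non-decreasing.
\end{proof}

\subsection{Rows and columns}

We use the parameters
\[
D=2c,\qquad t=(BD)^{4k},\qquad H=\lceil\log(4k^2(D+1)nX)\rceil,\qquad \eta=\frac1{XH^2t^{2k+6}},\qquad q=q(\eta).
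\]
Note that $H=\Theta(\log n)$, $t\le n^{O(1)}$, and $q\le XB^{O(1)}\log^3n$.

The \emph{columns of level $j$} are the $t^j$ half-open intervals of length $t^{-j}$ that partition $[0,1)$. Each has $t$ \emph{children} at the next level. Every column $C$ receives an independent sample $S(C)$ of $q$ uniform points of $C$. We regard all samples as drawn in advance; the algorithm will query only a few of them.

The \emph{rows of level $j$} are intervals that partition $\Omega$. Each is \emph{adjacent} to at most $D$ columns of the same level. At level $0$ there is one row, $\Omega$, and it is adjacent to the one column. Given a row $R$ of level $j$, let
\[
P(R)=\{x : g(x)\in R,\ \text{and } x\in S(C')\text{ for a child $C'$ of a column adjacent to $R$}\}.
\]
We cut $R$ into its \emph{children} by scanning $P(R)$ in increasing order of $g$. A new child starts at any point that would otherwise raise to $D+1$ the number of level-$(j+1)$ columns represented in the current child. A child is adjacent to the columns represented in it. Thus every child but the last is adjacent to exactly $D$ columns. If $P(R)$ is empty, then $R$ has a single child, adjacent to nothing.

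The construction has two immediate properties.
\begin{itemize}
\item[(A1)] If a row and a column of level $j+1$ are adjacent, then so are their parents.
\item[(A2)] If $R$ and $C$ are adjacent, then a child $R'$ of $R$ is adjacent to a child $C'$ of $C$ if and only if $S(C')$ meets $C'\times R'$.
\end{itemize}
Two columns are \emph{neighbors} if they are adjacent to a common row. Let $S^+(C)$ be the union of the samples of the children of $C$ and of the children of its neighbors. It contains $P(R)$ for every row $R$ adjacent to $C$.

\begin{definition}
A column is \emph{active} if it has level $0$ or its parent is tame. An active column $C$ is
\begin{itemize}
\item a \emph{hub} if it is adjacent to more than $B$ rows;
\item \emph{lucky} if it is not a hub and $S^+(C)$ contains a grid;
\item \emph{tame} otherwise.
\end{itemize}
\end{definition}

All ancestors of a tame column are tame. The rows do not depend on this classification, so it can be computed locally.

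\begin{lemma}\label{lem:access}
Given a column $C$ of level at most $H$, we can decide whether it is active with at most $(H+1)t^2q$ queries. If it is, we also learn its type, its adjacent rows and their adjacent columns. If it is lucky, the queried points contain a grid.
\end{lemma}

\begin{proof}
Walk down from level $0$ to $C$. Suppose we have reached an active column $C_0$, and we know its adjacent rows and their adjacent columns. If it is a hub, we stop. Otherwise we query $S^+(C_0)$, which has at most $(BD+1)tq\le t^2q$ points. This reveals whether $C_0$ is lucky, in which case we stop. It also determines the children of the rows adjacent to $C_0$, along with their adjacent columns. By (A1), these include all the rows adjacent to children of $C_0$.
\end{proof}

The next proof applies Fact~\ref{fact:MT} once inside each row and once inside each column. It is a variant of the count of wide and tall blocks in~\cite{MT04}.

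\begin{lemma}\label{lem:hubs}
The hubs of any one level have total measure at most $D^2/B$.
\end{lemma}

\begin{proof}
Let $N_j$ be the number of level-$j$ rows adjacent to an active column, so $N_0=1$. Let $\mathcal R$ be the set of level-$j$ rows adjacent to a tame column. Then $\#\mathcal R\le N_j$, and by (A1) every row counted by $N_{j+1}$ is a child of a row in $\mathcal R$.

For $R\in\mathcal R$, let $h(R)$ be its number of children, and let $s(R)$ be the number of level-$(j+1)$ columns meeting $P(R)$. The set $P(R)$ is grid-free, so Fact~\ref{fact:MT} gives $(h(R)-1)D\le c(h(R)+s(R))$. As $D=2c$, this says that $h(R)\le s(R)+2$.

Now let $C$ be a column adjacent to $d(C)\ge1$ rows of $\mathcal R$. It is tame or is a neighbor of a tame column, so the union of the samples of its children is grid-free. By Fact~\ref{fact:MT}, there are at most $c(d(C)+t)$ pairs $(R,C')$ in which $R\in\mathcal R$ and $C'$ is a child of $C$ meeting $P(R)$. Since $\sum_Cd(C)\le DN_j$, summing over $C$ gives $\sum_{R\in\mathcal R}s(R)\le c(DN_j+t^{j+1})$. Hence
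\[
N_{j+1}\le(2+cD)N_j+ct^{j+1}.
\]
We have $t\ge2(2+cD)$, so $N_j\le2ct^j=Dt^j$ by induction. Each row is adjacent to at most $D$ columns, so level $j$ has at most $DN_j/B\le D^2t^j/B$ hubs.
\end{proof}

\subsection{Clusters}

The \emph{distance} between two tame columns of the same level is their distance in the graph of neighboring tame columns. A tame column has at most $B(D-1)$ neighbors other than itself, so a ball of radius $k$ has at most $(BD)^k$ columns.

\begin{definition}
The \emph{roots for level $j$} are the columns of level $\max\{j-k,0\}$. For such a root $I$, the \emph{cluster} $V_j(I)$ is the union of the tame level-$j$ columns that are within distance $k$ of some tame level-$j$ column contained in $I$.
\end{definition}

A cluster consists of at most $t^k(BD)^k\le t^{k+1}$ columns. A single column could lie in as many as $(BD)^k$ clusters, but the average overlap does not grow with $B$.

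\begin{lemma}\label{lem:overlap}
For every level $j$ and every measurable $E\subseteq[0,1)$,
\[
\sum_I|V_j(I)\cap E|\le(D^2+1)^k\,|E|+\frac1B,
\]
where the sum is over the roots for level $j$. In particular, $\sum_I|V_j(I)|=O(1)$.
\end{lemma}

\begin{proof}
If $j\le k$ there is only one root, so assume $j>k$. Call a tame column of positive level \emph{scattered} if its adjacent rows have more than $D$ distinct parents.

Let $C$ be a tame column with $s$ scattered children. By (A1) and (A2), the sample of each of these children has points in more than $D$ of the at most $B$ rows adjacent to $C$. The union of these samples is grid-free, so $sD\le c(s+B)$, that is, $s\le B$. Therefore the scattered columns of any one level have total measure at most $B/t$.

Call a tame level-$j$ column \emph{irregular} if some column within distance $k$ of it is contained in a scattered column whose level is in $\{j-k+1,\dots,j\}$. The irregular columns have total measure at most $k(B/t)(BD)^k$, and each lies in at most $(BD)^k$ clusters. So they contribute at most $kB(BD)^{2k}/t\le1/B$ to the sum.

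It remains to show that any other tame level-$j$ column $C$ lies in at most $(D^2+1)^k$ clusters. For $0\le r\le k$, let $\mathcal A_r$ be the set of level-$(j-r)$ columns that contain a column within distance $r$ of $C$. Then $\mathcal A_0=\{C\}$, and $\mathcal A_k$ is the set of roots whose clusters contain $C$.

Let $r<k$ and let $Z$ be within distance $r+1$ of $C$. Then $Z$ equals or is a neighbor of some $Z'$ within distance $r$ of $C$. Let $W\in\mathcal A_r$ contain $Z'$. By (A1), the level-$(j-r-1)$ ancestor of $Z$ is either the parent of $W$, or is adjacent to the parent of a row adjacent to $W$. The column $W$ is tame and not scattered, so this leaves at most $1+D^2$ possibilities for each $W$. Hence $\#\mathcal A_{r+1}\le(D^2+1)\,\#\mathcal A_r$, as required.
\end{proof}

\subsection{Candidates}

To separate a copy inside a cluster, we use a Guillemot--Marx decomposition of a sample. A \emph{division} consists of a partition of $[0,1)$ and a partition of $\Omega$, each into finitely many intervals. These intervals are its \emph{vertical} and \emph{horizontal lines}, respectively, and the boxes they form are its \emph{cells}. Given a set $P$, a cell is \emph{occupied} if it meets $P$.

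\begin{lemma}\label{lem:divisions}
Let $P$ be grid-free and let $\Delta^*$ be a division with at most $M$ lines. There are divisions $\Delta_0,\dots,\Delta_s$, with $s=O(\log M)$, such that:
\begin{enumerate}
\item $\Delta_0$ has a single cell, while $\Delta_s$ refines $\Delta^*$ and has at most $8M$ lines.
\item Every line of $\Delta_i$ is a union of at most $8$ lines of $\Delta_{i+1}$.
\item Every line of every $\Delta_i$ contains at most $16c$ occupied cells.
\end{enumerate}
\end{lemma}

\begin{proof}
We build the sequence backwards, starting from a refinement of $\Delta^*$ in which every line contains at most one point of $P$. Given a division with $\ell$ lines, form at least $\ell/2-1$ disjoint pairs of consecutive parallel lines. Call a pair \emph{light} if its two lines together contain at most $16c$ occupied cells. There are at most $c\ell$ occupied cells, each lying in two lines, so at most $\ell/8$ pairs are not light. Merging any collection of light pairs preserves the third property.

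While $\ell>8M$, merge all the light pairs that lie within a line of $\Delta^*$. At most $M<\ell/8$ pairs do not lie within such a line, so at least $\ell/4-1\ge\ell/8$ pairs are merged. Let $\Delta_s$ be the division at which this stops. Next, while $\ell>8$, merge all the light pairs. Each of these rounds multiplies $\ell$ by at most $7/8$, so there are $O(\log M)$ of them. They give $\Delta_{s-1},\dots,\Delta_1$, and we finish with the one-cell division $\Delta_0$.
\end{proof}

A tuple of cells indexed by $A$ is \emph{connected} if the graph on $A$ that joins two elements when their cells share a line is connected. The first coordinates of an interval $R\subseteq\Omega$ form an interval of $\R$. Its interior, and the singletons of those endpoints that belong to it, are the \emph{value ranges} of $R$. There are at most three of them.

A \emph{candidate} is a tuple $T=(V_a,Z_a)_{a\in A}$, where $V_a\subseteq[0,1)$ and $Z_a\subseteq\R$ is an interval. It \emph{contains} $(x_a)_{a\in A}$ if $x_a\in V_a$ and $f(\iota(x_a))\in Z_a$ for all $a$. Its \emph{width} is $w(T)=\sum_a|V_a|$.

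Let $j<H$, and let $I$ be a root for level $j$ whose cluster $V=V_j(I)$ is nonempty. The candidates of $I$ are the following.
\begin{itemize}
\item \textbf{The root candidate.} Here $V_{a_0}=V\cap I$, all other $V_a$ equal $V$, and all $Z_a$ equal $\R$.
\item \textbf{A hub candidate for each $b\in A$.} Here $V_b$ is the union of the level-$(j+1)$ hubs inside $V$, all other $V_a$ equal $V$, and all $Z_a$ equal $\R$.
\item \textbf{Split candidates.} Draw a fresh sample $P_{j,I}$ of $q$ uniform points of $V$. If it contains a grid, there are no split candidates. Otherwise, let $\Delta^*$ be the coarsest division that has as lines all the tame level-$(j+1)$ columns inside $V$ and all the rows adjacent to them. It has at most $2(B+1)t^{k+2}+2\le t^{k+3}$ lines. Apply Lemma~\ref{lem:divisions} to $P_{j,I}$ and $\Delta^*$, with $M=t^{k+3}$.

Consider any $i<s$, any occupied cells $(J_a\times R_a)_{a\in A}$ of $\Delta_{i+1}$ whose containing cells in $\Delta_i$ are connected, and any value ranges $Z_a$ of $R_a$. Then $(J_a\cap V,Z_a)_{a\in A}$ is a split candidate if $A$ has a partition into two nonempty parts with the following property. For $a,b$ in different parts, $J_a$ lies strictly left of $J_b$ whenever $a<b$, and $Z_a$ lies strictly below $Z_b$ whenever $\pi(a)<\pi(b)$.
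\end{itemize}
Let $\calT_j$ be the collection of all candidates of all roots for level $j$, each labeled by its root.

To \emph{explore} a root, we find its cluster by breadth-first search using Lemma~\ref{lem:access}, apply that lemma to the children of all columns in the cluster, and query $P_{j,I}$. This determines the candidates of the root.

\begin{lemma}\label{lem:candidates}
For all outcomes of the samples and all $j<H$, exploring a root takes at most $XB^{O(1)}\log^4n$ queries, each root has at most $n^{O(1)}$ candidates, and $\sum_{T\in\calT_j}w(T)=O(\log n)$.
\end{lemma}

\begin{proof}
An exploration invokes Lemma~\ref{lem:access} $O(t^{k+2})$ times, which gives the first claim.

Fix a root, an index $i$, and a vertical line $J$ of $\Delta_{i+1}$. By the third property in Lemma~\ref{lem:divisions}, only $O(1)$ connected tuples of occupied cells of $\Delta_i$ have a cell in the line containing $J$. By the second property, each of them gives rise to $O(1)$ split candidates. So $J$ is used by $O(1)$ split candidates with this index $i$. Since $s=O(\log n)$, the root has $O(t^{k+3}\log n)$ candidates, of total width $O(|V_j(I)|\log n)$. The last claim follows from Lemma~\ref{lem:overlap}.
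\end{proof}

\subsection{The structural theorem}

Suppose that $\tau$ is feasible. Draw a solution $(i_a)$ from a distribution witnessing this, and then draw each $x_a$ uniformly from the segment of $i_a$. Let $\calW$ be the law of $\mathbf x=(x_a)_{a\in A}$. We consider only tuples that arise in this way, and we refer to probability under $\calW$ as \emph{mass}. For every measurable $E\subseteq[0,1)$,
\begin{equation}\label{eq:marginal}
\calW[x_a\in E]\le X_a\nu_a(E),\qquad\text{and hence}\qquad\calW[\text{some }x_a\in E]\le k^2X|E|.
\end{equation}
Put $p_j=\min\{1,Bt|I|\}$, where $I$ is any root for level $j$.

\begin{theorem}[Main structural result]\label{thm:structure}
Let $\tau$ be feasible. With probability at least $1/2$ over the samples, either the level-$0$ column is lucky, or the following holds. There are a level $j<H$ and a set of tuples of mass at least $1/(8H)$, each assigned to a candidate in $\calT_j$ that contains it. Writing $m(T)$ for the mass assigned to $T$, the candidates of any one root receive total mass at most $p_j$, and one of these alternatives holds:
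\begin{description}
\item[Grid:] whenever $m(T)>0$, exploring the root of $T$ queries a set containing a grid.
\item[Narrow:] $\displaystyle\sum_{T:\,m(T)>0}\min_a|V_a|=O(1/B)$.
\item[Split:] every $T$ with $m(T)>0$ is a split candidate.
\end{description}
\end{theorem}

\begin{proof}
Say that a point $x$ is \emph{tracked at level $j$} if its level-$j$ column is tame and is adjacent to the level-$j$ row containing $g(x)$. We first set aside the points that the samples fail to represent, and then follow the remaining tuples down the hierarchy.

\medskip\noindent\emph{Exceptional points.}
Call $x$ \emph{exceptional} if, for some $j<H$, one of the following holds:
\begin{itemize}
\item[(E1)] $x$ is tracked at level $j$ and its level-$(j+1)$ column is tame, but $x$ is not tracked at level $j+1$;
\item[(E2)] $x$ lies in a cluster $V_j(I)$ for which $P_{j,I}$ is grid-free, and its cell in the corresponding division $\Delta_s$ is unoccupied.
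\end{itemize}

Let $C'$ be a tame column of level $j+1$. A point $x\in C'$ satisfies (E1) exactly when $g(x)$ lies in one of the at most $B$ rows adjacent to the parent of $C'$, but in none of the at most $B$ rows adjacent to $C'$. These points form at most $2B$ boxes, and by (A2) the boxes avoid $S(C')$. Their measure is thus at most $2B$ times the supremum of the measures of the boxes in $C'$ avoiding $S(C')$. Summing this bound over all columns, tame or not, Fact~\ref{fact:net} shows that the points satisfying (E1) have expected measure at most $4BH\eta$.

For (E2), condition on the samples of the columns, which determine the clusters. The division $\Delta_s$ has $O(t^{2k+6})$ cells. By Fact~\ref{fact:net}, the unoccupied ones cover a part of $V_j(I)$ of expected measure $O(t^{2k+6}\eta\,|V_j(I)|)$. By Lemma~\ref{lem:overlap}, the sum over all $j$ and $I$ is $O(Ht^{2k+6}\eta)$.

By~\eqref{eq:marginal} and the choice of $\eta$, the tuples with an exceptional point have expected mass $O(1/H)$, which is at most $1/8$ for large $n$. So with probability at least $1/2$ their mass is at most $1/4$. Fix such an outcome of the samples, and assume that the level-$0$ column is not lucky. It is then tame.

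\medskip\noindent\emph{Following a tuple.}
A tuple $\mathbf x$ is \emph{intact at level $j$} if all its points are tracked at level $j$, and the graph on $A$ that joins $a,b$ when $x_a,x_b$ share a level-$j$ row or column is connected. Let $I_j(\mathbf x)$ be the root for level $j$ that contains $x_{a_0}$. Call a column $I$ \emph{dense} if $\calW[x_{a_0}\in I]\ge B|I|$.

The tuple \emph{survives to level $j$} if it is intact at levels $0,\dots,j$ and none of $I_0(\mathbf x),\dots,I_{j-1}(\mathbf x)$ is dense. Every tuple survives to level $0$. We need three facts about survival.

First, if $\mathbf x$ survives to level $j$, then by connectivity all its points lie in $V_j(I_j(\mathbf x))$.

Second, the tuples that survive to level $j$ and have a given root $I$ have mass at most $p_j$. For $j\le k$ we have $p_j=1$. For $j>k$, if such a tuple $\mathbf x$ exists, then the parent of $I$ is $I_{j-1}(\mathbf x)$. It is not dense, so $\calW[x_{a_0}\in I]<Bt|I|$.

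Third, the tuples that survive to level $H$ have mass at most $1/4$. Such a tuple has two points, with different indices and different $f$-values, that share a level-$H$ column or row. At most $n$ columns of this level meet two different segments. At most $n$ rows of this level contain points with two different $f$-values, and the tracked points in those rows lie in at most $Dn$ columns. So the tuple has a point in a fixed set of measure at most $(D+1)nt^{-H}$. The bound follows from~\eqref{eq:marginal} and the choice of $H$.

\medskip\noindent\emph{Why a tuple stops.}
At least half of the mass consists of tuples that have no exceptional point and, for some $j<H$, survive to level $j$ but not to level $j+1$. Let $\mathbf x$ be such a tuple and let $I=I_j(\mathbf x)$. The level-$(j+1)$ columns of its points are active. If they are all tame, then all its points are tracked at level $j+1$, since none satisfies (E1). Hence at least one of the following holds.
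\begin{enumerate}
\item Some $x_a$ lies in a lucky column of level $j+1$, or $P_{j,I}$ contains a grid.
\item $I$ is dense.
\item Some $x_b$ lies in a hub of level $j+1$.
\item $P_{j,I}$ is grid-free and all points of $\mathbf x$ are tracked at level $j+1$, but $\mathbf x$ is not intact at that level.
\end{enumerate}
Choose one level $j$ and one of the four cases that together account for mass at least $1/(8H)$. We assign each of the corresponding tuples to a candidate of its root $I_j(\mathbf x)$. By the second fact above, no root receives more than $p_j$.

In case 1, assign $\mathbf x$ to the root candidate. Exploring $I$ queries a set containing a grid, so the Grid alternative holds.

In case 2, again assign $\mathbf x$ to the root candidate. Here $|V_{a_0}|\le|I|$, and the dense columns of one level have total measure at most $1/B$. So the Narrow alternative holds.

In case 3, assign $\mathbf x$ to the hub candidate for $b$. Apply Lemma~\ref{lem:overlap} with $E$ the union of the level-$(j+1)$ hubs. By Lemma~\ref{lem:hubs}, the measures $|V_b|$ sum to $O(1/B)$ over all hub candidates. So the Narrow alternative holds.

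In case 4, consider the divisions $\Delta_0,\dots,\Delta_s$ of the root $I$. The level-$(j+1)$ rows and columns of the points of $\mathbf x$ are lines of $\Delta^*$. Since $\Delta_s$ refines $\Delta^*$, the cells of $\mathbf x$ in $\Delta_s$ are not connected. Its cells in $\Delta_0$ are connected. So there is an $i<s$ such that its cells in $\Delta_i$ are connected, while its cells $J_a\times R_a$ in $\Delta_{i+1}$ are not. These cells are occupied, because no $x_a$ satisfies (E2). Let $Z_a$ be the value range of $R_a$ that contains $f(\iota(x_a))$. Partition $A$ into one connected component of the cells $J_a\times R_a$ and the rest.

Let $a,b$ lie in different parts. If $a<b$, then $x_a<x_b$ and $J_a\ne J_b$, so $J_a$ lies left of $J_b$. If $\pi(a)<\pi(b)$, then in the same way $R_a$ lies below $R_b$. Their sets of first coordinates share at most one value $v$, which is then an endpoint of both. Thus $Z_a$ and $Z_b$ could meet only if both were $\{v\}$. This is impossible, as $x_a$ and $x_b$ have different $f$-values. So $(J_a\cap V_j(I),Z_a)_{a\in A}$ is a split candidate containing $\mathbf x$. Assigning $\mathbf x$ to it gives the Split alternative.
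\end{proof}

\section{The Algorithm}\label{sec:algorithm}

\subsection{High-level plan}

We prove the following statement. By Fact~\ref{fact:packing}, taking $m=\lceil\eps n/k\rceil$ gives Theorem~\ref{thm:intro-ub}.

\begin{theorem}\label{thm:ub}
There is an adaptive algorithm that, given $m\ge1$ and query access to $f\colon[n]\to\R$ with at least $m$ pairwise disjoint $\pi$-copies, outputs a $\pi$-copy with probability at least $9/10$. Its query complexity is at most
\[
\frac nm\cdot2^{O\left(\sqrt{\log(n/m)\,\log\log n}\right)}\cdot(\log n)^{O(1)}.
\]
\end{theorem}

Let $L=\lceil\log^5n\rceil$, and let $B$ be an integer with $L^{2k}\le B\le n$, to be chosen at the end. The next lemma describes one step of the recursion.

\begin{lemma}\label{lem:reduce}
There are a constant $\kappa=\kappa(k)$ and a randomized procedure $\Reduce$ with the following properties. Given a task $\tau$ with $\#A\ge2$ and $X(\tau)\le n^{2k}$, it outputs a list of tasks on the same set $A$.
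\begin{enumerate}
\item Every solution of a listed task $\tau'$ is a solution of $\tau$, and $X'_a\le LX_a$ for all $a$. Moreover, either $\tau'$ is split, or $X'_a\le LX_a/B$ for some $a$.
\item The expected number of queries is at most $B^\kappa X(\tau)$. The expected sum of the sizes of the listed tasks is at most $LX(\tau)$.
\item If $\tau$ is feasible, then with probability at least $1/L$ the procedure queries a $\pi$-copy or lists a feasible task.
\end{enumerate}
\end{lemma}

\begin{framed}
\noindent Subroutine $\Search(\tau)$
\begin{enumerate}
\item If $A=\{a\}$, query $\lceil3X_a\rceil$ independent samples from $\mu_a$ and stop.
\item Otherwise, repeat the following $4L$ times with fresh randomness. Run $\Reduce(\tau)$. For each listed task, run $\Search$ on its two halves if it is split, and on the task itself if it is not.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:ub} assuming Lemma~\ref{lem:reduce}]
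Let $\tau_0$ be the task with $A=[k]$ in which every $\mu_a$ is uniform, $Y_a=\R$, and $X_a=n/m$. Its solutions are the $\pi$-copies. The uniform distribution on $m$ disjoint copies shows that it is feasible. We run $\Search(\tau_0)$ and look for a $\pi$-copy among the queried indices.

\medskip\noindent\emph{Depth.}
Define
\[
\Phi(\tau)=2\,\#A+2\log_B\prod_{a\in A}X_a,
\]
which is always at least $2$. Passing to a listed task that is not split multiplies the product by at most $L^k/B\le B^{-1/2}$. Passing to a half of a split task decreases $\#A$. It multiplies the product by at most $L^k\le B^{1/2}$, since the omitted factors are at least $1$. Either way, $\Phi$ drops by at least $1$, so we may argue by induction on $\lfloor\Phi\rfloor$. Every task that arises has size at most $B^{\Phi(\tau_0)/2}=(Bn/m)^k\le n^{2k}$, as Lemma~\ref{lem:reduce} requires.

\medskip\noindent\emph{Success probability.}
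We claim that if $\tau$ is feasible, then with probability at least $0.95$ the indices queried by $\Search(\tau)$ contain a solution of $\tau$ or a $\pi$-copy. If $A=\{a\}$, feasibility implies that the solutions have $\mu_a$-probability at least $1/X_a$. The failure probability is then at most $e^{-3}<0.05$.

Otherwise, consider one repetition. With probability at least $1/L$, it queries a $\pi$-copy or lists a feasible task. In the latter event, by induction, the one or two recursive calls for that task all succeed with probability at least $0.9$. This yields a $\pi$-copy or a solution of $\tau$. So all $4L$ repetitions fail with probability at most $(1-0.9/L)^{4L}<0.05$.

\medskip\noindent\emph{Query complexity.}
We claim that for any task that arises, feasible or not, the expected number of queries is at most $B^\kappa X(\tau)(12L^2)^{\Phi(\tau)}$. This is clear if $\#A=1$. Otherwise, by induction and the second item of Lemma~\ref{lem:reduce}, the expectation is at most
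\[
4L\Big(B^\kappa X(\tau)+2B^\kappa\cdot LX(\tau)\cdot(12L^2)^{\Phi(\tau)-1}\Big)\le B^\kappa X(\tau)(12L^2)^{\Phi(\tau)}.
\]
Since $\Phi(\tau_0)=2k+2k\log_B(n/m)$, the bound for $\tau_0$ is
\[
\frac nm\cdot B^\kappa\cdot(\log n)^{O(1+\log(n/m)/\log B)}.
\]
Choose $\log B=\big\lceil2k\log L+\sqrt{\log(n/m)\log\log n}\,\big\rceil$. Then $L^{2k}\le B\le n$ for large $n$, and the bound takes the stated form. Finally, abort the run if it exceeds $20$ times this bound. By Markov's inequality, the success probability remains at least $0.9$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduce}: sampling the candidates}

We use the notation of Section~\ref{sec:structure} for the task $\tau$. There are at most $Bt/p_j$ roots for level $j$, so Lemma~\ref{lem:candidates} gives $\#\calT_j\le n^{O(1)}/p_j$. Let $\sigma=1/(8H)$. Fix an integer $U=O(\log n)$ large enough that, for all $j<H$ and all outcomes of the samples,
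\begin{equation}\label{eq:U}
\#\calT_j\cdot p_j2^{-U}\le\sigma/4.
\end{equation}

Let $\rho>0$, and let $T=(V_a,Z_a)_{a\in A}$ be a candidate with $\nu_a(V_a)>0$ for all $a$. Define $\tau_{T,\rho}$ by
\[
\mu'_a(i)=\frac{\nu_a(V_a\cap\iota^{-1}(i))}{\nu_a(V_a)},\qquad Y'_a=Y_a\cap Z_a,\qquad X'_a=\frac{X_a\,\nu_a(V_a)}{\rho}.
\]
Every solution of $\tau_{T,\rho}$ is a solution of $\tau$. If $T$ is a split candidate, then $\tau_{T,\rho}$ is split, because $\iota$ is non-decreasing.

\begin{framed}
\noindent Subroutine $\Reduce(\tau)$
\begin{enumerate}
\item Choose $j\in\{0,\dots,H-1\}$ and $u\in\{0,\dots,U\}$ uniformly, and put $\rho=p_j2^{-u}$.
\item Explore each root for level $j$ independently with probability $p_j$.
\item Select each candidate of each explored root independently with probability $2^{-u}$.
\item For each selected $T$, list $\tau_{T,\rho}$ provided that $1\le X'_a\le LX_a$ for all $a$, and that either $T$ is a split candidate or $X'_a\le LX_a/B$ for some $a$.
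\end{enumerate}
\end{framed}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
The first item is enforced by Step 4.

For the second item, at most $Bt$ roots are explored in expectation. Lemma~\ref{lem:candidates} and $B\ge\log n$ then bound the expected number of queries by $B^{O(1)}X$. Given the samples, $j$ and $u$, each candidate is selected with probability $\rho$, and its task has size at most $kXw(T)/\rho$. So the expected sum of the sizes is at most $kX\sum_{T\in\calT_j}w(T)=O(X\log n)\le LX$.

For the third item, fix an outcome of the samples for which the conclusion of Theorem~\ref{thm:structure} holds. Such outcomes have probability at least $1/2$. Suppose first that the level-$0$ column is lucky. With probability $1/H$ we choose $j=0$ and explore this column, since $p_0=1$. By Lemmas~\ref{lem:access} and~\ref{lem:grid}, we then query a $\pi$-copy.

Otherwise, let $j$ and $m(\cdot)$ be given by the theorem. Let $K$ be a sufficiently large constant multiple of $\log^2n$. Among the candidates with $m(T)>0$, discard
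\begin{itemize}
\item those with $m(T)<p_j2^{-U}$;
\item those with $w(T)>Km(T)$;
\item under the Narrow alternative, those with $\min_a|V_a|>Km(T)/B$.
\end{itemize}
Each of the three classes has mass at most $\sigma/4$. This follows from~\eqref{eq:U}, from Lemma~\ref{lem:candidates}, and from the Narrow alternative, respectively.

The remaining candidates have total mass at least $\sigma/4$, and each satisfies $p_j2^{-U}\le m(T)\le p_j$. So there is a $u\in\{0,\dots,U\}$ such that, with $\rho=p_j2^{-u}$, the remaining candidates with $\rho\le m(T)<2\rho$ have total mass at least $\sigma/(4(U+1))$. Call these candidates \emph{good}.

Suppose Step 1 chooses this pair $(j,u)$. Let $n_I$ be the number of good candidates of the root $I$. Then $n_I\rho\le p_j$, that is, $n_I2^{-u}\le1$. So a good candidate of $I$ is selected with probability
\[
p_j\big(1-(1-2^{-u})^{n_I}\big)\ge p_j\cdot\frac{n_I2^{-u}}2=\frac{n_I\rho}2.
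\]
These events are independent for different roots, and $\sum_In_I\rho\ge\sigma/(8(U+1))$. Hence some good candidate is selected with probability $\Omega(\log^{-2}n)$. Including the samples and Step 1, the probability is $\Omega(\log^{-4}n)$, which is at least $1/L$ for large $n$.

It remains to check that selecting a good candidate $T$ suffices. Under the Grid alternative, its root has been explored, so a $\pi$-copy has been queried by Lemma~\ref{lem:grid}. Under the other two alternatives, condition $\calW$ on the tuple being assigned to $T$, and put $i_a=\iota(x_a)$. By~\eqref{eq:marginal} and $m(T)\ge\rho$,
\[
\Pr[i_a=i]\le\frac{X_a\,\nu_a(V_a\cap\iota^{-1}(i))}{\rho}=X'_a\,\mu'_a(i).
\]
Summing over $i$ gives $X'_a\ge1$. Since $T$ contains every tuple assigned to it, $(i_a)$ is a solution of $\tau_{T,\rho}$ with probability $1$. So this task is feasible.

Finally, $\nu_a(V_a)\le k\,w(T)\le2kK\rho$, so $X'_a\le2kKX_a\le LX_a$ for all $a$. Under the Split alternative, $T$ is a split candidate. Under the Narrow alternative, some $a$ has $\nu_a(V_a)\le2kK\rho/B$, and then $X'_a\le LX_a/B$. In both cases Step 4 lists the feasible task $\tau_{T,\rho}$.
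\end{proof}

\section{Lower Bound}\label{sec:lb}

We include the standard argument for completeness.

\begin{proof}[Proof of Proposition~\ref{prop:intro-lb}]
Let $m=\lceil\eps n\rceil\le2\eps n$. Choose $N=\lfloor n/(km)\rfloor\ge1/(4k\eps)$ disjoint blocks of $km$ consecutive indices. For $b\in[N]$, let $f_b$ vanish outside the $b$-th block. Inside the block, let it take the value $\pi(1)$ on the first $m$ indices, the value $\pi(2)$ on the next $m$, and so on. Then $f_b$ has $m$ disjoint $\pi$-copies, so it is $\eps$-far from $\pi$-free. The zero sequence is $\pi$-free.

Run an algorithm making $Q$ queries on the zero sequence, and choose $b$ uniformly and independently. With probability at least $1-Q/N$ it never queries the $b$-th block, in which case it behaves identically on $f_b$. Distinguishing the two with probability $2/3$ therefore requires $Q\ge N/3$.
\end{proof}

Together with Theorem~\ref{thm:intro-ub}, this proves Corollary~\ref{cor:exponent}.

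\end{document}
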